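\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4}
\usepackage[all]{xy}

\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{lemma}[proposition]{\sc Lemma}
\newtheorem{corollary}[proposition]{\sc Corollary}
\newtheorem{theorem}[proposition]{\sc Theorem}

\newcommand{\KK}{{\rm KK}}
\newcommand{\bKK}{\mathbf{KK}}
\newcommand{\K}{{\rm K}}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\End}{{\rm End}}
\newcommand{\Fun}{{\rm Fun}}
\newcommand{\CW}{{\rm CW}}
\newcommand{\cw}{{\rm cw}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}
\title[The classification of noncommutative principal bundles]{The classification of noncommutative principal bundles by the coherent Chern-Weil homomorphism}
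\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the Chern-Weil homomorphism of a noncommutative principal $G$-bundle to a homotopy coherent action of the dominant weights on the base in bivariant K-theory, and prove that the lift is a classifying map. If $G$ is a compact connected Lie group with torsion-free fundamental group, irreducible principal bundles over any unital Kirchberg algebra $B$ correspond bijectively to homotopy classes of such actions. The same invariant classifies all bundles with separable nuclear base up to concordance. No universal coefficient theorem is assumed. For $SU(2)$ the classifying set is $\KK(B,B)$, and for simply connected groups it depends only on the rank. For rational bases in the bootstrap class, the invariant is a differential graded module over the algebra of cotraces. The hypothesis on $G$ is necessary, and a twisted invariant handles all compact connected Lie groups.
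\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Chern-Galois character \cite{bh} assigns cyclic homology classes of the base to a noncommutative principal bundle. Hajac and Maszczyk \cite{hm} extended it to a Chern-Weil homomorphism on the space of cotraces, which they proposed as a Cartan model. They interpreted this homomorphism as the effect of a conjectural classifying map, and suggested that a higher homotopy structure lies behind it. A classifying map should have two properties: it should determine the bundle, and every such map should come from a bundle.

The aim of this paper is to construct a refinement of the Chern-Weil homomorphism with both properties. We work with free actions of a compact Lie group $G$ on unital C*-algebras $A$, which are the C*-algebraic principal coactions of $\cO(G)$ \cite{bdh}. The module associated with a representation $V$ is a bimodule over the base $B=A^G$, so it has a class $\cw_A(V)\in\KK(B,B)$. The homomorphism ${\rm chw}_n$ of \cite{hm} is recovered from the commutative diagram
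$$\xymatrixcolsep{4em}\xymatrix{
R(G)\ar[d]_{\chi}\ar[r]^-{\cw_A}&\KK(B,B)\ar[r]^-{x\,\mapsto\, x[1]}&\K_0(B)\ar[d]^{{\rm ch}_n}\\
\cO(G)^{\rm tr}\ar[rr]^-{{\rm chw}_n}&&{\rm HC}_{2n}(B).}$$
Call $G$ a \emph{Hodgkin group} if it is connected and $\pi_1(G)$ is torsion-free. Then $R(G)$ is isomorphic to the monoid ring of the monoid $P$ of dominant weights. We lift $\cw_A$ to an $A_\infty$-homomorphism $\CW(A)$ from $P$ to the space $\End\, B$ of KK-endomorphisms of $B$, and call it the \emph{coherent Chern-Weil homomorphism}.

Our main result, Theorem~\ref{main}, says that it gives a bijection
\begin{equation}\label{bij}
\CW:\ \Bun_G(B)\stackrel{\cong}{\longrightarrow}[P,\End\, B]
\end{equation}
for every Hodgkin group and every unital Kirchberg algebra $B$, that is, every unital, separable, nuclear, simple, purely infinite C*-algebra. On the left are the isomorphism classes of principal bundles over $B$ which are irreducible, meaning $B'\cap A=\CC$. On the right are homotopy classes. These bundles serve as normal forms for all bundles with separable nuclear base, which are therefore classified up to concordance (Corollary~\ref{conc}). A version with projective representations holds for all connected $G$. The untwisted statement fails for every compact Lie group which is not a Hodgkin group (Theorem~\ref{sharp}).

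The right-hand side of (\ref{bij}) is computable. An irreducible $SU(2)$-bundle over $B$ is determined by a single element of $\KK(B,B)$, and every element occurs. In higher rank the homotopies carry information. For instance, the Cuntz algebra $\cO_{n+1}$ carries exactly $n^3$ irreducible $SU(3)$-bundles, on which $\cw$ takes $n^2$ values. The higher invariants are a noncommutative phenomenon: for classical bundles they are determined by the K-theory classes of the associated vector bundles (Proposition~\ref{classical}).

There are two structural consequences. First, the cotraces are a Cartan model in a strong sense, since differential graded modules over them classify rational bundles (Corollary~\ref{cartan}). Second, the classification does not see the root system. Simply connected groups of equal rank, such as $E_8$ and $SU(2)^8$, have equivalent Kasparov categories, and their irreducible bundles over $B$ correspond bijectively, with isomorphic total spaces (Theorem~\ref{rank}).

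The central step is Theorem~\ref{equiv}, which describes the whole category $\KK^G$ in non-equivariant terms. Its proof also applies to $SU_q(2)$ and to the free orthogonal and unitary quantum groups (Theorem~\ref{quantum}). For these we obtain a classification only up to equivariant KK-equivalence. We make no claim about general coalgebras.

We end by placing these results among earlier ones. Our passage from KK-equivalences to isomorphisms rests on the dynamical Kirchberg-Phillips theorem of Gabe and Szab\'o \cite{gs}, and on the description by Izumi \cite{iz} and Mukohara \cite{mu} of the actions to which it applies. These theorems reduce the problem to that of determining the objects of $\KK^G$. For this we use the generation theorem of Meyer and Nest \cite{mn2}; see also \cite{go}. Our invariant is a strictly commutative fragment of the dual action of Roberts \cite{ro}.

Inside the bootstrap class, Rosenberg and Schochet \cite{rs} gave a spectral sequence for $\KK^G$, and Bentmann and Meyer \cite{bm} classified the objects whose K-theory has projective dimension at most two, which covers rank one. Under Rokhlin-type hypotheses, actions were classified by Gardella \cite{ga} and by Arano and Kubota \cite{ak}. For tori, (\ref{bij}) is dual to the classification of outer $\ZZ^r$-actions \cite{im,me,gs}. Kitamura \cite{ki} studied which modules over fusion rings occur as K-groups. For finite groups, Bunke and D\"unzinger \cite{bd} describe a subcategory of $\KK^G$ by modules in non-equivariant KK-theory.

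\section{Homotopy category of diagrams}

All C*-algebras are separable. Let $\bKK$ be the $\infty$-category obtained from them by inverting the KK-equivalences \cite{ln,bel}. It is stable, has countable colimits, and its homotopy category is Kasparov's category $\KK$. Countable $c_0$-sums become coproducts, and semisplit extensions become fibre sequences. The minimal tensor product makes $\bKK$ symmetric monoidal and preserves countable colimits in each variable. We refer to \cite{lu} for $\infty$-categories. A \emph{localizing} subcategory is a triangulated subcategory closed under countable sums, and hence under retracts.

\subsection{Recognizing a category of diagrams}
Let $\Lambda$ be a countable category, and let $\cD(\Lambda)$ be the homotopy category of $\Fun(\Lambda,\bKK)$. Isomorphisms, sums and fibre sequences of diagrams are detected objectwise. Evaluation at an object $a$ has a left adjoint $F_a$, given by
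\begin{equation}
(F_aC)(b)=\bigoplus_{\Lambda(a,b)}C.
\end{equation}

\begin{lemma}\label{bar}
Every $X\in\cD(\Lambda)$ lies in the localizing subcategory generated by the diagrams $F_a(X(b))$, for $a,b\in\Lambda$.
\end{lemma}
\begin{proof}
Let $U$ be evaluation at all objects and $F$ its left adjoint. The augmented simplicial object $(FU)^{\bullet+1}X\to X$ splits after applying $U$. Since $U$ preserves colimits and detects equivalences, $X$ is the geometric realization. The terms are countable sums of the stated diagrams, and a countable colimit is built from cones and countable sums.
\end{proof}

The next lemma is a variant of the Morita argument of Schwede and Shipley \cite{ss}.

\begin{lemma}\label{recog}
Let $\mathcal T$ be a triangulated category with countable sums, and let $\Phi:\mathcal T\to\cD(\Lambda)$ be an exact functor preserving them. Suppose that for all $a\in\Lambda$ and $C\in\KK$ we are given $L_aC\in\mathcal T$ and $\eta:C\to\Phi(L_aC)(a)$ such that
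\begin{enumerate}
\item[(a)] $f\mapsto\Phi(f)_a\circ\eta$ is a bijection $\mathcal T(L_aC,A)\to\KK(C,\Phi(A)(a))$ for all $A$;
\item[(b)] the morphism $F_aC\to\Phi(L_aC)$ adjoint to $\eta$ is invertible;
\item[(c)] the objects $L_aC$ generate $\mathcal T$ as a localizing subcategory.
\end{enumerate}
Then $\Phi$ is an equivalence.
\end{lemma}
\begin{proof}
The objects $A'$ such that $\mathcal T(A',A)\to\cD(\Lambda)(\Phi A',\Phi A)$ is bijective for all $A$ form a localizing subcategory. It contains every $L_aC$, because (b) identifies this map with the one in (a). By (c), $\Phi$ is fully faithful. Its essential image is therefore localizing, and it is everything by (b) and Lemma~\ref{bar}.
\end{proof}

\subsection{Coherently commuting endomorphisms}
Regard a countable monoid $P$ as a category with one object $0$. Let $[P,\End\,B]$ be the set of isomorphism classes of pairs $(X,\xi)$, where $X\in\cD(P)$ and $\xi:B\to X(0)$ is a KK-equivalence. It is the set of components of the homotopy fibre over $B$ of the evaluation map $\Fun(P,\bKK)^\simeq\to\bKK^\simeq$. This fibre is the space of $A_\infty$-homomorphisms from $P$ to $\End\,B:={\rm Map}_{\bKK}(B,B)$. Every pair defines a ring homomorphism $\ZZ[P]\to\KK(B,B)$, which we call its \emph{primary part}.

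\begin{lemma}\label{low}
The primary part gives a bijection $[\NN,\End\,B]\cong\KK(B,B)$. It maps $[\NN^2,\End\,B]$ onto the set of commuting pairs $(x,y)$ in $\KK(B,B)$, and the fibre over $(x,y)$ is a torsor under
\begin{equation}\label{second}
\KK_1(B,B)\big/\big([x,\KK_1(B,B)]+[y,\KK_1(B,B)]\big).
\end{equation}
\end{lemma}
\begin{proof}
As an $\infty$-category, $\NN$ is free on one endomorphism, which gives the first claim. It follows that an $\NN^2$-diagram is an $\NN$-diagram with an endomorphism, that is, a pair $x,y$ with a homotopy $xy\simeq yx$. The space of such data is the homotopy fibre over $0$ of the commutator map $(\End\,B)^2\to\End\,B$. On $\pi_1$ at $(x,y)$ this map is $(a,b)\mapsto[a,y]+[x,b]$. Now use the exact homotopy sequence.
\end{proof}

For $d\in\ZZ^r$, let $\CC_d\in\cD(\NN^r)$ be the external tensor product of the $\NN$-diagrams given by $d_i\in\ZZ=\KK(\CC,\CC)$.

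\begin{lemma}\label{transl}
For $n\in\ZZ^r$ there is an autoequivalence $\tau_n$ of $\cD(\NN^r)$ which commutes with evaluation at $0$ and with the functors $-\otimes C$, adds $n_i$ to the class of the $i$-th generator, and sends $\CC_d$ to $\CC_{d+n}$.
\end{lemma}
\begin{proof}
An $\NN^r$-diagram is a module over the monoid algebra $\mathbf 1[x_1]\otimes\cdots\otimes\mathbf 1[x_r]$ in $\bKK$, where $\mathbf 1=\CC$ is the tensor unit. The algebra $\mathbf 1[x_i]=\bigoplus_\NN\mathbf 1$ is the free associative algebra on one generator, so $x_i\mapsto x_i+n_i$ defines an automorphism of it. Let $\tau_n$ be restriction of scalars along the tensor product of these automorphisms.
\end{proof}

\begin{lemma}\label{point}
The primary part $[\NN^r,\End\,\CC]\to\ZZ^r$ is onto. Each fibre is identified with a generalized cohomology group of the $r$-torus, which is free abelian of rank $2^{r-1}-r$.
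\end{lemma}
\begin{proof}
By Lemma~\ref{transl} it suffices to treat the fibre over $(1,\dots,1)$. Let $\Omega$ be the identity component of $\End\,\CC$. It is an infinite loop space under composition, because $\CC$ is the tensor unit. The fibre is the set of based homotopy classes of maps from the torus $B\NN^r\simeq(S^1)^r$ to $B\Omega$. Stably, the torus is a wedge of $\binom rk$ spheres $S^k$ for each $k\geq1$. The group $\pi_kB\Omega$ is $\ZZ$ for odd $k\geq3$, and is zero otherwise.
\end{proof}

\section{Weight diagrams of $G$-algebras}

\subsection{Commuting dual endomorphisms}
Let $G$ be a compact connected Lie group of rank $r\geq1$. Write $G=\widetilde G/Z$, where $\widetilde G$ is a Hodgkin group and $Z$ is finite and central. If $G$ is a Hodgkin group, take $Z=1$.

The derived group of $\widetilde G$ is simply connected. Hence the monoid $P$ of dominant weights of $\widetilde G$ is isomorphic to $\NN^s\times\ZZ^{r-s}$. Let $V_1,\dots,V_r$ be the irreducible representations whose highest weights are the standard basis vectors. The last $r-s$ of them are one-dimensional. For $\lambda=(n_1,\dots,n_r)\in P$ put $V^\lambda=\bigotimes_iV_i^{\otimes n_i}$. By highest weight theory,
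\begin{equation}\label{basis}
\ZZ[P]\stackrel{\cong}{\longrightarrow}R(\widetilde G),\qquad\lambda\mapsto[V^\lambda].
\end{equation}
Let $\Lambda_G$ be the category whose objects are the characters $a\in\widehat Z$, and whose morphisms $a\to b$ are the $\lambda\in P$ with $\lambda|_Z=b-a$. For a Hodgkin group, $\Lambda_G=P$.

Take $r$ copies $\cH_i$ of $\ell^2\otimes L^2(\widetilde G)$ and equivariant unitaries $u_i:V_i\otimes\cH_i\to\cH_i$. Put $\cH=\cH_1\otimes\cdots\otimes\cH_r$. Let $\rho_i$ be the endomorphism of $\cK(\cH)=\bigotimes_i\cK(\cH_i)$ which acts on the $i$-th factor alone, by
\begin{equation}\label{rho}
k\mapsto u_i(1_{V_i}\otimes k)u_i^*.
\end{equation}
The $\rho_i$ are equivariant, commute strictly, and are invertible for $i>s$. So they define an action $\rho$ of $P$. Each $\rho_\lambda$ is again of the form (\ref{rho}), for an equivariant unitary $V^\lambda\otimes\cH\to\cH$.

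Let $\cH^a\subseteq\cH$ be the subspace on which $Z$ acts by $a$. Then $D_a:=\cK(\cH^a)$ is a $G$-algebra, and $\rho_\lambda(D_a)\subseteq D_b$ for $\lambda:a\to b$. We define the \emph{weight diagram} of a $G$-algebra $A$ by
\begin{equation}
\Phi(A)(a)=(D_a\otimes A)^G,\qquad\Phi(A)(\lambda)=\rho_\lambda\otimes{\rm id}_A.
\end{equation}

\begin{lemma}\label{descend}
The weight diagram defines an exact functor $\Phi:\KK^G\to\cD(\Lambda_G)$ preserving countable sums.
\end{lemma}
\begin{proof}
Comparing multiplicities gives $\cH^a\cong L^2(G)\otimes\cH^a$. Hence, naturally in $A$,
\begin{equation}\label{cross}
\Phi(A)(a)\cong\big(\cK(L^2G)\otimes D_a\otimes A\big)^G\cong(D_a\otimes A)\rtimes G.
\end{equation}
By Kasparov's descent, $\Phi$ inverts every $*$-homomorphism which is a $\KK^G$-equivalence. In particular it is homotopy invariant and stable. It takes split extensions to split extensions of diagrams, so it factors through $\KK^G$ by the universal property \cite{th}. It commutes with suspensions, mapping cones and $c_0$-sums already at the level of C*-algebras. These define the triangles and sums of $\KK^G$ \cite{mn1}.
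\end{proof}

\subsection{Generators}
For each $a\in\widehat Z$ choose an irreducible representation $W_a$ of $\widetilde G$ on which $Z$ acts by $a$, with $W_0$ trivial. Consider the $G$-algebra $M_a=\cK(W_a^*)$. Choose a projection $e_a\in D_a\otimes M_a$ onto a line of invariant vectors in $\cH^a\otimes W_a^*$. For a C*-algebra $C$ with the trivial action, put
\begin{equation}
L_aC=M_a\otimes C,\qquad\eta:C\to\Phi(L_aC)(a),\quad c\mapsto e_a\otimes c.
\end{equation}

\begin{lemma}\label{ab}
Conditions {\rm(a)} and {\rm(b)} of Lemma~\ref{recog} hold.
\end{lemma}
\begin{proof}
Let $j:\Phi(A)(a)\to D_a\otimes A$ be the inclusion. It is natural for $*$-homomorphisms, and so for all morphisms of $\KK^G$. In view of (\ref{cross}), the Green-Julg theorem says that composition with $j$ is a bijection
$$\KK(C,\Phi(A)(a))\to\KK^G(C,D_a\otimes A).$$
It carries the map in (a) to $f\mapsto(1_{D_a}\otimes f)\circ j\eta$. Now $j\eta:C\to D_a\otimes M_a\otimes C$ is an equivariant corner embedding, so it is invertible in $\KK^G$. Taking $C=\CC$ shows also that $D_a\otimes-$ is an autoequivalence. This proves (a).

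For (b), note that $\Phi(L_aC)(b)=\cK(\cH^b\otimes W_a^*)^G\otimes C$, so we may take $C=\CC$. The algebra $\cK(\cH^b\otimes W_a^*)^G$ is a sum of copies of $\cK(\ell^2)$, one for each irreducible representation on which $Z$ acts by $b-a$. Sending a projection to its range identifies its $\K_0$ with the part of $R(\widetilde G)$ of degree $b-a$. The $\lambda$-th summand of $(F_a\CC)(b)$ is mapped to the projection $(\rho_\lambda\otimes{\rm id})(e_a)$, whose range is $V^\lambda$. By (\ref{basis}) we get an isomorphism in K-theory. Both sides are countable sums of copies of $\CC$ in $\KK$, so it is a KK-equivalence.
\end{proof}

The following is a form of the theorem of Meyer and Nest \cite{mn2}. We include a proof of the version we need.

\begin{lemma}\label{gen}
The localizing subcategory $\mathcal S$ generated by the objects $L_aC$ is $\KK^G$.
\end{lemma}
\begin{proof}
Let $T$ be a maximal torus and $\cF=G/T$. We first show that $C(\cF)$ is a retract of a finite sum of algebras $M_a$.

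Since $\cF$ has an invariant complex structure, Poincar\'e duality \cite{ka} provides morphisms $\Theta:\CC\to C(\cF)\otimes C(\cF)$ and $\epsilon:C(\cF)\otimes C(\cF)\to\CC$ in $\KK^G$ with $(1\otimes\epsilon)(\Theta\otimes1)=1$. By McLeod's K\"unneth theorem \cite{mc}, the group $\K^0_{\widetilde G}(\cF\times\cF)$ is spanned by exterior products $\cL\boxtimes\cL'$ of equivariant line bundles. It is graded by $\widehat Z$, and its part of degree zero is $\K^0_G(\cF\times\cF)$. So $\Theta$ is an integral combination of products in which $Z$ acts on $\cL$ by some $a$ and on $\cL'$ by $-a$.

For such a product, the $G$-bundle $W_a^*\otimes\cL$ with its left $M_a$-action defines $l\in\KK^G(M_a,C(\cF))$. The $G$-bundle $W_a\otimes\cL'$ with its right $M_a$-action defines $m\in\KK^G(\CC,M_a\otimes C(\cF))$. Since $W_a\otimes_{M_a}W_a^*=\CC$, we have $\cL\boxtimes\cL'=(l\otimes1)m$. Therefore
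$$(1\otimes\epsilon)\big((\cL\boxtimes\cL')\otimes1\big)=l\circ(1_{M_a}\otimes\epsilon)(m\otimes1)$$
factors through $M_a$. Summing, the identity of $C(\cF)$ factors through a finite sum of algebras $M_a$. Thus $C(\cF)\otimes C\in\mathcal S$ whenever $C$ has the trivial action.

Next, $\KK^T$ is generated by algebras with the trivial action. Indeed, Baaj-Skandalis duality \cite{bs} turns this into the strong Baum-Connes property of $\ZZ^r$ \cite{mn1}. Induction from $T$ to $G$ is exact and preserves sums. Hence $C(\cF)\otimes A={\rm Ind}_T^G{\rm Res}^G_TA$ lies in $\mathcal S$ for every $G$-algebra $A$. Finally, the Dolbeault operator of $\cF$ has index $1\in R(G)$, so $A$ is a retract of $C(\cF)\otimes A$.
\end{proof}

\subsection{The equivariant Kasparov category}
We call an object of $\KK^G$ or $\KK$ \emph{nuclear} if it is isomorphic to a nuclear algebra. A diagram is nuclear if all its values are. For any compact group, the nuclear objects form a localizing subcategory. This is because every class in $\KK^G_1$ comes from an equivariantly semisplit extension, and nuclearity passes to extensions and $c_0$-sums.

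\begin{theorem}\label{equiv}
For every compact connected Lie group $G$, the weight diagram is an equivalence of triangulated categories
$$\Phi:\KK^G\stackrel{\simeq}{\longrightarrow}\cD(\Lambda_G).$$
An object $A$ is nuclear if and only if $\Phi(A)$ is.
\end{theorem}
\begin{proof}
Lemmas \ref{descend}, \ref{ab} and \ref{gen} verify the hypotheses of Lemma~\ref{recog}. If $A$ is nuclear, so is $\Phi(A)$ by (\ref{cross}). Conversely, Lemma~\ref{bar} and (b) put $A$ in the localizing subcategory generated by the objects $M_a\otimes\Phi(A)(b)$.
\end{proof}

\subsection{Free quantum groups}
Let $\mathbb G$ be $SU_q(2)$ with $0<q<1$, or a free orthogonal or unitary quantum group $O_F^+$, $U_F^+$ with $F$ of size at least three. Let $u$ be its fundamental representation. Let $P$ be the free monoid on $u$ in the first two cases, and on $u,\bar u$ in the third. Banica's fusion rules \cite{ba} give $R(\mathbb G)\cong\ZZ[P]$.

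\begin{theorem}\label{quantum}
There is an equivalence $\KK^{\mathbb G}\simeq\cD(P)$ under which the crossed product is evaluation at $0$. Thus isomorphism classes in $\KK^{\mathbb G}$ correspond to isomorphism classes of objects of $\KK$ equipped with one endomorphism, or with two for $U_F^+$.
\end{theorem}
\begin{proof}
We use the convention in which $V\otimes\mathcal E$ is an equivariant Hilbert module for every representation $V$ and equivariant Hilbert module $\mathcal E$. Put $\cH=\ell^2\otimes L^2(\mathbb G)$ and
$$\Phi(A)(0)=\cK(\cH\otimes A)^{\mathbb G}\cong\cK(\ell^2)\otimes(A\rtimes\mathbb G).$$
For each generator $V$ of $P$, an equivariant unitary $V\otimes\cH\to\cH$ defines a natural endomorphism as in (\ref{rho}). Since $P$ is free, there are no relations to check. As in Lemma~\ref{descend}, the universal property \cite{nv} makes $\Phi$ an exact functor on $\KK^{\mathbb G}$ preserving sums.

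Let $L_0C=C$, and define $\eta$ by an invariant line in $\cH$. Condition (a) of Lemma~\ref{recog} is the Green-Julg theorem for compact quantum groups \cite{nv}. Condition (b) follows from $R(\mathbb G)\cong\ZZ[P]$ exactly as in Lemma~\ref{ab}. Condition (c) is, by Baaj-Skandalis duality, the strong Baum-Connes property of the dual of $\mathbb G$, proved in \cite{vo,vv}. The last assertion holds because $P$ is free as an $\infty$-category.
\end{proof}

\section{The coherent Chern-Weil homomorphism}

A \emph{principal $G$-bundle} is a nonzero unital C*-algebra $A$ with a free action of a compact Lie group $G$. Freeness is equivalent to principality of the Peter-Weyl comodule algebra \cite{bdh}. It is also equivalent to the base $B=A^G$ being a full corner of $A\rtimes G$ \cite{dy}. The bundle is \emph{irreducible} if $B'\cap A=\CC$.

For a unital Kirchberg algebra $B$, let $\Bun_G(B)$ be the set of classes of irreducible principal bundles whose base is identified with $B$. Two bundles are in the same class if there is an equivariant $*$-isomorphism between them whose restriction to $B$ has class $1\in\KK(B,B)$. Equivalently, the restriction is asymptotically inner \cite{ph}.

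Let $G$ be connected. By (\ref{cross}), for every principal bundle the map
$$\xi_A:B\to\Phi(A)(0),\qquad b\mapsto e_0\otimes b,$$
is a full corner embedding, and so a KK-equivalence. We define the \emph{coherent Chern-Weil homomorphism} to be
\begin{equation}
\CW(A):=(\Phi(A),\xi_A).
\end{equation}
For any finite-dimensional representation $V$ of $G$, formula (\ref{rho}) defines an endomorphism of $D_0$ which is multiplication by $[V]$ in $\KK^G$. It sends $e_0$ to a projection with range $V$. Under $\xi_A$ it therefore induces the class $\cw_A(V)\in\KK(B,B)$ of the associated bimodule $(V\otimes A)^G$. So for a Hodgkin group the primary part of $\CW(A)$ is $\cw_A$. Applied to $[1]$, the class $\cw_A(V)$ gives the associated projective module. The diagram in the introduction is thus the factorization of the Chern-Galois character proved in \cite{hm}, up to the choice of conventions for left and right.

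\subsection{Irreducible models}
We use the following known results for a compact Lie group $G$. An action is \emph{isometrically shift-absorbing} if the central sequence algebra contains an equivariant copy of $L^2(G)$ as a Hilbert space of isometries \cite[Def.~3.7]{gs}. This property passes to corners by invariant projections.
\begin{enumerate}
\item[(K1)] An irreducible principal bundle with Kirchberg base is a Kirchberg algebra with an isometrically shift-absorbing action \cite[Thm.~1.2]{iz}. Conversely, for such an action on a Kirchberg algebra $A$, the algebra $A^G$ is a Kirchberg algebra with trivial relative commutant, and $A\rtimes G$ is simple \cite{mu}.
\item[(K2)] For two such actions on unital Kirchberg algebras, every $\KK^G$-equivalence preserving $[1]\in\K_0^G$ is the class of an equivariant $*$-isomorphism \cite[Thm.~6.2, Cor.~6.4]{gs}. For trivial $G$ this is the Kirchberg-Phillips theorem \cite{ph}.
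\item[(K3)] Every nuclear $G$-algebra has an equivariant embedding, invertible in $\KK^G$, into a Kirchberg algebra with such an action \cite[Thm.~3.13]{gs}; see also \cite{me}.
\end{enumerate}

\begin{lemma}\label{model}
Let $A_1$ be a nuclear $G$-algebra and $v\in\K_0^G(A_1)$. There are an irreducible principal bundle $A$ with Kirchberg base and a $\KK^G$-equivalence $A_1\to A$ taking $v$ to $[1]$. If $A_1\neq0$ is unital and $v=[1]$, the equivalence can be taken to be a unital embedding.
\end{lemma}
\begin{proof}
Take $A_1\to A_2$ as in (K3). By (K1), $\K_0^G(A_2)=\K_0(A_2^G)$, and $A_2^G$ is simple and purely infinite. Hence the image of $v$ is the class of a nonzero projection $p\in A_2^G$. In the unital case, let $p$ be the image of $1$. The full corner $A=pA_2p$ is $\KK^G$-equivalent to $A_2$, and (K1) applies to it.
\end{proof}

\subsection{The classification}

\begin{theorem}[Classification of principal bundles]\label{main}
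Let $G$ be a compact connected Lie group and $B$ a unital Kirchberg algebra. Then $\CW$ is a bijection from $\Bun_G(B)$ onto the set of isomorphism classes of pairs $(X,\xi)$, where $X\in\cD(\Lambda_G)$ is nuclear and $\xi:B\to X(0)$ is a KK-equivalence. In particular, for a Hodgkin group,
$$\Bun_G(B)\cong[P,\End\,B].$$
\end{theorem}
\begin{proof}
The map is well defined because $\xi_A$ is natural for equivariant $*$-homomorphisms. By Lemma~\ref{ab} there is a natural isomorphism $\K_0^G(A)\cong\K_0(\Phi(A)(0))$. For a principal bundle it sends $[1_A]$ to $\xi_A[1_B]$.

Suppose that $\CW(A)\cong\CW(A')$. By Theorem~\ref{equiv} there is an invertible $f\in\KK^G(A,A')$ with $\Phi(f)_0\,\xi_A=\xi_{A'}$. Then $f[1_A]=[1_{A'}]$. By (K1) and (K2), $f$ is the class of an equivariant $*$-isomorphism $\phi$. We have
$$\xi_{A'}\circ[\phi|_B]=\Phi(\phi)_0\circ\xi_A=\xi_{A'},$$
so $[\phi|_B]=1$. This proves injectivity.

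Now let $(X,\xi)$ be given. By Theorem~\ref{equiv}, $X\cong\Phi(A_1)$ for a nuclear $G$-algebra $A_1$. Apply Lemma~\ref{model} to $v=\xi[1_B]$. We get an irreducible bundle $A$ with Kirchberg base and an isomorphism $\theta:X\to\Phi(A)$ such that the equivalence $\xi_A^{-1}\theta_0\,\xi\in\KK(B,A^G)$ preserves units. By the Kirchberg-Phillips theorem, it is the class of a $*$-isomorphism $B\to A^G$. With this identification of the base, $\theta$ is an isomorphism $(X,\xi)\cong\CW(A)$.
\end{proof}

Unital equivariant $*$-homomorphisms are the noncommutative bundle maps. We call two principal bundles \emph{concordant} if both admit such a homomorphism into a third principal bundle, inducing KK-equivalences of the bases.

\begin{corollary}\label{conc}
Let $G$ be a Hodgkin group. The assignment $A\mapsto(\Phi(A),[1])$ is a bijection from concordance classes of principal bundles with nuclear base onto isomorphism classes of pairs $(X,v)$, where $X\in\cD(P)$ is nuclear and $v\in\K_0(X(0))$. Up to equivariant isomorphism, each class contains exactly one irreducible bundle with Kirchberg base.
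\end{corollary}
\begin{proof}
Isomorphisms in $\cD(P)$ are detected at the object $0$, so concordant bundles have isomorphic invariants. A bundle with nuclear base is nuclear \cite{dlrz}. By Lemma~\ref{model} it embeds unitally, by a $\KK^G$-equivalence, into an irreducible bundle with Kirchberg base. If two bundles have isomorphic invariants, these models are isomorphic by Theorem~\ref{equiv} and (K2), so the bundles are concordant. Surjectivity follows from Theorem~\ref{equiv} and Lemma~\ref{model}.
\end{proof}

\subsection{Cotraces as a Cartan model}
Let $G$ be a Hodgkin group. The algebra $S=R(G)\otimes\QQ$ is the rational form of the algebra of cotraces, $S\otimes_\QQ\CC=\cO(G)^{\rm tr}$. Call a C*-algebra \emph{rational} if it is nuclear, lies in the bootstrap class, and its K-groups are $\QQ$-vector spaces.

\begin{corollary}\label{cartan}
Concordance classes of principal $G$-bundles with rational base correspond bijectively to quasi-isomorphism classes of pairs $(M,v)$. Here $M$ is a $\ZZ/2$-graded differential $S$-module with countable homology, and $v\in H_0(M)$. The same pairs classify the irreducible bundles with rational Kirchberg base up to equivariant isomorphism. One has $H_*(M)=\K_*(B)$ and ${\rm chw}_n(c)={\rm ch}_n(cv)$ for $c\in S$.
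\end{corollary}
\begin{proof}
K-theory identifies the bootstrap class in $\bKK$ with the $\infty$-category of $KU$-modules with countable homotopy groups; see \cite[Thm.~1]{bd}. As an associative ring spectrum, $KU\otimes\QQ$ is the differential graded algebra $\QQ[\beta^{\pm1}]$, with $\beta$ of degree two and zero differential. So a $P$-diagram with rational value is a differential graded module over $\QQ[P][\beta^{\pm1}]=S[\beta^{\pm1}]$ with countable homology. This is the same as a $\ZZ/2$-graded differential $S$-module with countable homology. Now apply Corollary~\ref{conc}. The action of $S$ on homology is given by $\cw_A$, whence the last formula.
\end{proof}

\subsection{Independence of the root system}

\begin{theorem}\label{rank}
Let $G$ and $G'$ be simply connected compact Lie groups of the same rank. Then $\KK^G\simeq\KK^{G'}$ as triangulated categories. For every unital Kirchberg algebra $B$ there is a bijection $\Bun_G(B)\cong\Bun_{G'}(B)$ under which corresponding total spaces are isomorphic C*-algebras.
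\end{theorem}
\begin{proof}
Both categories are equivalent to $\cD(\NN^r)$. Let $D$ be the diagram $(\cK(\cH),\rho)$ with the $G$-action forgotten. It is the external tensor product of the $\NN$-diagrams $(\cK(\cH_i),\rho_i)$. By Lemma~\ref{low}, $D\cong\CC_d$ with $d_i=\dim V_i$. Likewise $D'\cong\CC_{d'}$ for $G'$. Put $\tau=\tau_{d'-d}$. Using Theorem~\ref{main}, define the bijection $A\mapsto A'$ by $\CW(A')=(\tau\Phi(A),\xi_A)$.

To compare total spaces, note that evaluation at $1\in G$ gives $\Phi(C(G)\otimes C)\cong D\otimes C$. By Theorem~\ref{equiv} and Frobenius reciprocity,
$$\cD(\NN^r)(\Phi(A),D\otimes C)\cong\KK^G(A,C(G)\otimes C)\cong\KK(A,C).$$
Here $f\in\KK(A,C)$ corresponds to $(1\otimes f)j_A$, where $j_A:\Phi(A)\to D\otimes A$ is the inclusion. Since $\tau(D\otimes C)\cong D'\otimes C$, the morphisms $\tau(j_A)$ and $j_{A'}$ have the same universal property. So there is a KK-equivalence $f:A\to A'$ with $(1\otimes f)\tau(j_A)=j_{A'}$. Evaluate at $0$ and compose with $\xi_A$. This shows that $f$ is compatible with the two inclusions of $B$, so it preserves units. The Kirchberg-Phillips theorem gives $A\cong A'$.
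\end{proof}

\subsection{Primary and higher classes}

\begin{corollary}\label{explicit}
Let $B$ be a unital Kirchberg algebra.
\begin{enumerate}
\item The class $x=\cw_A(\CC^2)$ gives a bijection $\Bun_{SU(2)}(B)\cong\KK(B,B)$. The total space fits into an exact triangle $B\xrightarrow{2-x}B\to A$.
\item For $G=SU(2)^2$, $SU(3)$, $Sp(2)$ or $G_2$, every commuting pair $(x,y)$ in $\KK(B,B)$ occurs as $(\cw_A(V_1),\cw_A(V_2))$. The bundles with a given pair form a torsor under the group {\rm(\ref{second})}.
\item For simply connected $G$ of rank $r$, the map $\cw:\Bun_G(\cO_\infty)\to\ZZ^r$ is onto, and its fibres are the groups of rank $2^{r-1}-r$ in Lemma~\ref{point}.
\item The elements of $\Bun_{SO(3)}(B)$ correspond to nuclear algebras $B_1$ equipped with classes in $\KK(B,B_1)$ and $\KK(B_1,B)$, up to KK-equivalences of $B_1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Combine Theorem~\ref{main} with Lemmas \ref{low} and \ref{point}. For (4), the category $\Lambda_{SO(3)}$ is free on two objects with one arrow in each direction. For the triangle, regard $SU(2)$ as the boundary of the unit ball of $\CC^2$. Equivariant Bott periodicity gives a triangle $\CC\to\CC\to C(SU(2))$ whose first arrow is the Euler class $2-[\CC^2]$. Tensor it with $A$ and apply $\Phi(-)(0)$.
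\end{proof}

For example, the irreducible $SU(2)$-bundles over $\cO_\infty$ are labelled by $m\in\ZZ$, and for $m\neq2$ the total space is $\cO_{|m-2|+1}$. For $B=\cO_{n+1}$ both $\KK(B,B)$ and $\KK_1(B,B)$ are $\ZZ/n$. This gives $n$ bundles for $SU(2)$ and $n^3$ for each group in (2).

Thus $\cw$ alone is not a complete invariant in rank two. For classical bundles, however, the homotopies add nothing. The proof is a K-theoretic form of the Koszul model of a principal bundle.

\begin{proposition}\label{classical}
Let $G$ be a Hodgkin group and $Q\to Y$ a principal $G$-bundle over a compact metrizable space. Then $\CW(C(Q))\in[P,\End\,C(Y)]$ depends only on the classes $E_i=[Q\times_GV_i]\in\K^0(Y)$.
\end{proposition}
\begin{proof}
We work in the tensor triangulated category $\KK^{G\ltimes Y}$ \cite{mn1}, with $G$ acting trivially on $Y$. Its unit $C(Y)$ has graded endomorphism ring $\K^*(Y)[P]$. Put $z_i=[V_i]-E_i$, and let $N$ be the tensor product of the cones of the $z_i$. The object $N$ and the morphism $C(Y)\to N$ depend only on the $E_i$.

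The unit morphism $C(Y)\to C(Q)$ annihilates each $z_i$, so it extends to each cone. Multiplying these extensions in the commutative algebra $C(Q)$, we get $\kappa:N\to C(Q)$ under $C(Y)$. The $z_i$ form a regular sequence with quotient $\K^*(Y)$. Hence the composite
$$\xi:C(Y)\stackrel{\eta}{\longrightarrow}\Phi(C(Y))(0)\longrightarrow\Phi(N)(0)$$
is an isomorphism in K-theory. Both ends lie in the bootstrap class, so $\xi$ is a KK-equivalence. Since $\Phi(\kappa)_0\,\xi=\xi_{C(Q)}$, the morphism $\Phi(\kappa)$ is an isomorphism $(\Phi(N),\xi)\cong\CW(C(Q))$.
\end{proof}

Coherence also obstructs existence. The ring used below is a standard example of the failure of divided powers; compare \cite[\S3]{bo}.

\begin{proposition}
If $G$ is a Hodgkin group of rank at least seven, there are a unital Kirchberg algebra $B$ and a unital ring homomorphism $R(G)\to\KK(B,B)$ which is not $\cw_A$ for any principal bundle $A$ over $B$.
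\end{proposition}
\begin{proof}
Put $y_1=x_1x_2$, $y_2=x_3x_4$, $y_3=x_5x_6$, and
$$q=y_1+y_2+y_3,\quad w=y_1y_2+y_1y_3+y_2y_3,\quad M=\mathbb F_2[x_1,\dots,x_6]/(x_1^2,\dots,x_6^2,q).$$
Consider the sum of the coefficients of the three monomials of $w$. This functional vanishes on the defining ideal and equals $1$ on $w$. Hence $w\neq0$ in $M$.

Let $n=\dim M$, and let $B$ be KK-equivalent to $\cO_3^{\oplus n}\oplus(\Sigma\cO_3)^{\oplus n}$. We have $\KK(\cO_3,\cO_3)=\mathbb F_2$. So $x_1,\dots,x_6$ act on both summands, by their matrices of multiplication in $M$. Let $x_7$ map the first summand to the second by $n$ copies of the generator of $\KK(\cO_3,\Sigma\cO_3)={\rm Ext}(\ZZ/2,\ZZ/2)$, and let it vanish on the second. The seven classes commute and have square zero. Send $V_i$ to $1+x_i$ for $i\leq7$, and to $1$ otherwise.

Suppose this is the primary part of a $P$-diagram. Then $x_7$ lifts to an endomorphism of the restricted $\NN^6$-diagram. Let $N$ be $\K_1$ of its cone. This is a $\ZZ[x_1,\dots,x_6]$-module. As $x_7$ vanishes on K-theory, there is an exact sequence of modules $0\to M\to N\to M\to0$. By the choice of $x_7$, we have $N\cong(\ZZ/4)^n$ as a group. Hence $N/2N\cong M$. By Nakayama's lemma $N$ is cyclic, so it is a quotient ring of $\ZZ[x_1,\dots,x_6]$ reducing to $M$.

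In this ring $x_i^2$ and $q$ lie in $2N$. Thus $y_j^2=0$ and $0=q^2=2w$. Since $N$ is free over $\ZZ/4$, we get $w\in2N$. This contradicts $w\neq0$ in $M$.
\end{proof}

\subsection{Necessity of the hypothesis on the structure group}
The algebra $\cO_2$ is zero in $\bKK$, so the space $\End\,\cO_2$ is contractible. The next theorem therefore shows that, outside the Hodgkin groups, no invariant consisting of homotopy classes of maps into $\End\,B$ can be complete.

\begin{theorem}\label{sharp}
A nontrivial compact Lie group $G$ is a Hodgkin group if and only if $\Bun_G(\cO_2)$ has exactly one element.
\end{theorem}
\begin{proof}
One direction is Theorem~\ref{main}. Suppose $G$ is not a Hodgkin group. Then some element $t$ of finite order has disconnected centralizer $H$, with $t\in H^0$. If $G$ is disconnected, take $t=1$. Otherwise take the exponential of the barycentre of an alcove of the derived group, a point fixed by the torsion subgroup of $\pi_1(G)$; compare \cite{bor}. Choose $g\in H\setminus H^0$ of finite order.

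Let $\Gamma=\langle t\rangle$ and $Y=G/\Gamma$. Right translation by $g$ is an equivariant automorphism $\gamma$ of $C(Y)$. Let $A_1$ be the homotopy colimit in $\KK^G$ of
$$C(Y)\xrightarrow{1-\gamma}C(Y)\xrightarrow{1-\gamma}C(Y)\longrightarrow\cdots.$$
It is nuclear, and $A_1\rtimes G$ lies in the bootstrap class. Since $g$ centralizes $\Gamma$, the map $\gamma$ is the identity on $\K_G^*(Y)=R(\Gamma)$. So $A_1\rtimes G$ has zero K-theory and is zero in $\KK$.

We claim that $A_1\neq0$ in $\KK^G$. The points $\Gamma$ and $g\Gamma$ lie in different components of the fixed manifold $Y^t$. Indeed, lift a path in $Y^t$ starting at $\Gamma$ to a path $h_s$ in $G$ starting at $1$. Then $h_s^{-1}th_s$ stays in the finite set $\Gamma$, so $h_s\in H^0$, while $g\Gamma$ is disjoint from $H^0$.

By Segal's localization theorem \cite{se}, the functions $y\mapsto{\rm tr}(t\,|\,E_y)$, for $\Gamma$-vector bundles $E$ on $Y$, span the locally constant functions on $Y^t$. Some of them separate $\Gamma$ from $g\Gamma$. Hence $\gamma$ acts nontrivially on $\K^0_\Gamma(Y)\otimes\CC$. It has finite order, so it has an eigenvalue other than $1$. Therefore $\K_0^\Gamma(A_1)\neq0$, which proves the claim.

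Apply Lemma~\ref{model} to $A_1$ and to $\cO_2$ with the trivial action. We obtain two irreducible bundles which are not $\KK^G$-equivalent. Their bases are unital Kirchberg algebras which are zero in $\KK$, so both are isomorphic to $\cO_2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ak} Y.~Arano, Y.~Kubota, \emph{Compact Lie group actions with continuous Rokhlin property}, arXiv:1512.06333.
\bibitem{bs} S.~Baaj, G.~Skandalis, \emph{C*-alg\`ebres de Hopf et th\'eorie de Kasparov \'equivariante}, K-Theory 2 (1989).
\bibitem{ba} T.~Banica, \emph{Le groupe quantique compact libre $U(n)$}, Comm. Math. Phys. 190 (1997).
\bibitem{bdh} P.~F.~Baum, K.~De Commer, P.~M.~Hajac, \emph{Free actions of compact quantum groups on unital C*-algebras}, Doc. Math. 22 (2017).
\bibitem{bm} R.~Bentmann, R.~Meyer, \emph{A more general method to classify up to equivariant KK-equivalence}, arXiv:1405.6512.
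\bibitem{bo} P.~Berthelot, A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton Univ. Press, 1978.
\bibitem{bor} A.~Borel, \emph{Sous-groupes commutatifs et torsion des groupes de Lie compacts connexes}, T\^ohoku Math. J. 13 (1961).
\bibitem{bh} T.~Brzezi\'nski, P.~M.~Hajac, \emph{The Chern-Galois character}, C. R. Math. Acad. Sci. Paris 338 (2004).
\bibitem{bd} U.~Bunke, B.~D\"unzinger, \emph{$G$-categories, bootstrap classes and UCT}, arXiv:2609.28254.
\bibitem{bel} U.~Bunke, A.~Engel, M.~Land, \emph{A stable $\infty$-category for equivariant KK-theory}, arXiv:2102.13372.
\bibitem{dy} K.~De Commer, M.~Yamashita, \emph{A construction of finite index C*-algebra inclusions from free actions of compact quantum groups}, Publ. RIMS 49 (2013).
\bibitem{dlrz} S.~Doplicher, R.~Longo, J.~E.~Roberts, L.~Zsid\'o, \emph{A remark on quantum group actions and nuclearity}, Rev. Math. Phys. 14 (2002).
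\bibitem{gs} J.~Gabe, G.~Szab\'o, \emph{The dynamical Kirchberg-Phillips theorem}, Acta Math. 232 (2024).
\bibitem{ga} E.~Gardella, \emph{KK-theory of circle actions with the Rokhlin property}, arXiv:1405.2469.
\bibitem{go} M.~Goffeng, \emph{The Pimsner-Voiculescu sequence for coactions of compact Lie groups}, Math. Scand. 110 (2012).
\bibitem{hm} P.~M.~Hajac, T.~Maszczyk, \emph{The cyclic-homology Chern-Weil homomorphism for principal coactions}, arXiv preprint, December 2017.
\bibitem{iz} M.~Izumi, \emph{Minimal compact group actions on C*-algebras with simple fixed point algebras}, arXiv:2405.03231.
\bibitem{im} M.~Izumi, H.~Matui, \emph{$\ZZ^2$-actions on Kirchberg algebras}, Adv. Math. 224 (2010).
\bibitem{ka} G.~G.~Kasparov, \emph{Equivariant KK-theory and the Novikov conjecture}, Invent. Math. 91 (1988).
\bibitem{ki} K.~Kitamura, \emph{Actions of tensor categories on Kirchberg algebras}, arXiv:2405.18429.
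\bibitem{ln} M.~Land, T.~Nikolaus, \emph{On the relation between K- and L-theory of C*-algebras}, Math. Ann. 371 (2018).
\bibitem{lu} J.~Lurie, \emph{Higher algebra}, 2017.
\bibitem{mc} J.~McLeod, \emph{The K\"unneth formula in equivariant K-theory}, in: Lecture Notes in Math. 741, Springer, 1979.
\bibitem{me} R.~Meyer, \emph{On the classification of group actions on C*-algebras up to equivariant KK-equivalence}, Ann. K-Theory 6 (2021).
\bibitem{mn1} R.~Meyer, R.~Nest, \emph{The Baum-Connes conjecture via localisation of categories}, Topology 45 (2006).
\bibitem{mn2} R.~Meyer, R.~Nest, \emph{An analogue of the Baum-Connes isomorphism for coactions of compact groups}, Math. Scand. 100 (2007).
\bibitem{mu} M.~Mukohara, \emph{Inclusions of simple C*-algebras arising from compact group actions}, arXiv:2401.13989.
\bibitem{nv} R.~Nest, C.~Voigt, \emph{Equivariant Poincar\'e duality for quantum group actions}, J. Funct. Anal. 258 (2010).
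\bibitem{ph} N.~C.~Phillips, \emph{A classification theorem for nuclear purely infinite simple C*-algebras}, Doc. Math. 5 (2000).
\bibitem{ro} J.~E.~Roberts, \emph{Cross products of von Neumann algebras by group duals}, Symposia Math. 20 (1976).
\bibitem{rs} J.~Rosenberg, C.~Schochet, \emph{The K\"unneth theorem and the universal coefficient theorem for equivariant K-theory and KK-theory}, Mem. Amer. Math. Soc. 348 (1986).
\bibitem{ss} S.~Schwede, B.~Shipley, \emph{Stable model categories are categories of modules}, Topology 42 (2003).
\bibitem{se} G.~Segal, \emph{Equivariant K-theory}, Publ. Math. IH\'ES 34 (1968).
\bibitem{th} K.~Thomsen, \emph{The universal property of equivariant KK-theory}, J. Reine Angew. Math. 504 (1998).
\bibitem{vv} R.~Vergnioux, C.~Voigt, \emph{The K-theory of free quantum groups}, Math. Ann. 357 (2013).
\bibitem{vo} C.~Voigt, \emph{The Baum-Connes conjecture for free orthogonal quantum groups}, Adv. Math. 227 (2011).
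\end{thebibliography}

\end{document}
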